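# Almost all multipliers of a rational map have large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huguin proved that a rational map whose multipliers all lie in a number field is a power, Chebyshev or Lattès map. We show that, for every other rational map, all but an exponentially small proportion of the multipliers of period $n$ have degree exponential in $n$. If the map is not postcritically finite, we show that only finitely many cycles have a multiplier of bounded degree, and that all but finitely many numbers are the multiplier of at most $2d-2$ cycles, where $d$ is the degree of the map.

## 1. Introduction

Let $f\in\mathbb C(z)$ have degree $d\ge2$. We write $f^n$ for its iterates, and $\lambda(C)$ or $\lambda(x)$ for the multiplier of a cycle $C\ni x$. "Period" means exact period. The map $f$ is *exceptional* if it is a power map, a Chebyshev map or a Lattès map. It is *postcritically finite* (PCF) if all its critical points have finite orbits. Exceptional maps are PCF.

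For a field $K\subset\mathbb C$ and $\alpha\in\mathbb C$, put
$$\delta_K(\alpha)=\min_{e\ge1}\,[K(\alpha^e):K]\ \le\ [K(\alpha):K]\le\infty .$$

### Previous results

The multipliers of an exceptional map are integers of an imaginary quadratic field [Mi]. Ji and Xie [JX] proved the converse, settling a conjecture of Milnor. This was strengthened in three steps.

- Huguin [Hu] proved that $f$ is exceptional if all its multipliers lie in a number field.
- Ji, Xie and Zhang [JXZ] proved the same if $\delta_K(|\lambda(C)|)=1$ for a number field $K$ and all but finitely many $C$. They also showed that the nonzero numbers $|\lambda(C)|$ generate a group of infinite rank when $f$ is not exceptional.
- G.-R. Zhang [Zh] proved that $f$ is exceptional if $\delta_K(|\lambda(C)|)$ is bounded for some finitely generated field $K$. This is the strongest result known to us.

For a non-exceptional map, these theorems give infinitely many cycles whose multipliers lie outside $K$. They leave open the possibility that almost all multipliers are rational.

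### New results

**Theorem A.** *Let $f\in\mathbb C(z)$ be non-exceptional of degree $d\geq 2$, and let $K\subset\mathbb C$ be a finitely generated field. There are $\eta,M>0$ such that, for all $n,D\ge1$,*
$$\#\{x \text{ of period } n:\ \delta_K(\lambda(x))\le D\}\le M\,D\,d^{(1-\eta)n}.$$

There are $(1+o(1))d^n$ points of period $n$. So all but an exponentially small proportion of them have a multiplier of degree greater than $d^{\eta n/2}$ over $K$. This growth is optimal up to the value of $\eta$, because the degree is at most $d^n+1$ when $f\in K(z)$. In particular, Huguin's conclusion holds as soon as a proportion $e^{-o(n)}$ of the points of period $n$ have their multiplier in $K$, for $n$ in some infinite set.

For maps that are not PCF we obtain finiteness.

**Theorem B.** *Let $f\in\mathbb C(z)$ have degree $d\ge 2$ and not be PCF. Let $K\subset\mathbb C$ be a finitely generated field.*

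1. *For every $D$, only finitely many cycles satisfy $\delta_K(\lambda(C))\le D$ or $\delta_K(|\lambda(C)|)\le D$.*
2. *For every $\varepsilon>0$, the cycles in (1) of period at most $n$ contain $O_{f,K,\varepsilon}((nD)^{2+\varepsilon})$ points in total.*
3. *All but finitely many complex numbers are the multiplier of at most $2d-2$ cycles.*
4. *A subgroup of $\mathbb C^*$ of finite rank contains $\lambda(C)$ or $|\lambda(C)|$ for only finitely many cycles $C$.*

For example, $z^2+1$ has only finitely many cycles with multiplier in any given number field. By (2), almost all multipliers of period $n$ of a non-PCF map have degree at least $d^{(1/2-\varepsilon)n}$. The bound $2d-2$ in (3) is sharp for every $d$ (§6).

The arithmetic core of Theorem B is the following result. It is a version of Ih's conjecture [BIR] for whole cycles and a critical base point.

**Theorem C.** *Let $f$ be defined over a number field $K$, and let $c$ be a critical point with infinite orbit. Let $S$ be a finite set of places of $K$ containing the archimedean ones. Then all but finitely many cycles contain a point congruent to $c$ at some place of $\overline K$ not above $S$.*

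We do not prove finiteness for non-exceptional PCF maps. For those maps, Theorem A concerns $\lambda$ and not $|\lambda|$.

Section 3 follows a strategy of Ferraguti and Pagano [FP], which rests on congruences of Amoroso and Zannier [AZ]. Reduction of a wandering critical point modulo primes was applied to multipliers in [JXZ]. The idea of combining equidistribution with Zdunik's theorem, used in §5, is Huguin's.

In §§2–5, $f$ is defined over a number field $K$, and "conjugate" refers to $\operatorname{Gal}(\overline K/K)$. Implied constants depend only on $f$, $K$ and data that have been fixed.

## 2. Energy estimates

We recall standard facts from [BR, Chapter 10] and [FRL1]. For each place $v$ of $K$, fix an embedding $\overline K\subset\mathbb C_v$ and put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. Let $\|x,y\|_v\le1$ be the chordal distance, and put $\ell_v(x,y)=-\log\|x,y\|_v$. Call $v$ *good* if it is finite and $f$ has good reduction at $v$.

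Let $\mu_v$ be the canonical measure on the Berkovich line, which is the Riemann sphere if $v$ is archimedean. Its Arakelov–Green function has the form
$$g_v(x,y)=\ell_v(x,y)+b_v(x)+b_v(y).$$
Here $b_v$ is bounded and Hölder continuous, $b_v=0$ for good $v$, and $\int g_v(x,y)\,d\mu_v(y)=0$.

Let $\hat h$ be the canonical height. It satisfies $\hat h\circ f=d\,\hat h$ and vanishes exactly at the preperiodic points. Let $X$ be a Galois-stable set of $N\ge1$ periodic points, and put $E_v(X)=\sum_{x\ne y\in X}g_v(x,y)$. For $c\in\mathbb P^1(K)\setminus X$, the product formula gives
$$\sum_v n_vE_v(X)=0,\qquad \sum_v n_v\sum_{x\in X}g_v(x,c)=N\hat h(c).\tag{2.1}$$

Fix $v$ and drop it from the notation. For $T\ge1$, define a probability measure $m_{x,T}$ as follows. If $v$ is archimedean, it is uniform on the chordal circle of radius $e^{-T}$ about $x$. Otherwise it is the Dirac mass at the Berkovich point of the closed ball of that radius.

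The pairing $\langle\nu,\nu'\rangle=\iint g\,d\nu\,d\nu'$ is positive semidefinite on the span of these measures. For some $\alpha>0$,
$$\langle m_{x,T},m_{y,T}\rangle\le\min\{\ell(x,y),T\}+b(x)+b(y)+O(e^{-\alpha T}),\tag{2.2}$$
with equality, up to the error term, if $\ell(x,y)\le T-1$. This follows from the Hölder continuity of $b$ and the identity
$$\int\ell(z,y)\,dm_{x,T}(z)=\min\{\ell(x,y),T\}+O(e^{-2T}).$$

The next lemma is a form of the quantitative equidistribution theorem of Favre and Rivera-Letelier [FRL1]. We write $t_+=\max\{t,0\}$.

**Lemma 2.1.** *Fix $v$. There is $A_0\ge2$ such that, for every $X$ as above and every $T\ge A_0\log 2N$, the measure $\nu=\sum_{x\in X}m_{x,T}$ satisfies*
$$\langle\nu,\nu\rangle+\sum_{x\ne y\in X}(\ell(x,y)-T)_+\ll NT.\tag{2.3}$$
*Moreover $E_v(X)\le O(N\log 2N)$. If $v$ is archimedean and $\Phi$ is Lipschitz, then*
$$\Big|\sum_{x\in X}\Phi(x)-N\!\int\!\Phi\,d\mu\Big|\ll (NT)^{1/2}\|\nabla\Phi\|_2+Ne^{-T}\operatorname{Lip}\Phi .\tag{2.4}$$

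*Proof.* Take $A_0\ge1/\alpha$ and sum (2.2) over $X^2$. The left side of (2.3), which is nonnegative, is then at most $E_v(X)+O(NT)$.

Apply this at each of the finitely many places $w$ that are not good, with $T$ a constant multiple of $\log 2N$. It gives $E_w(X)\ge-O(N\log2N)$. At good places, $E_w(X)\ge0$. By (2.1), $E_v(X)\le O(N\log2N)$, and (2.3) follows.

If $v$ is archimedean, $\nu-N\mu$ is the Laplacian of a function whose Dirichlet energy is a constant multiple of $\langle\nu,\nu\rangle$. Cauchy–Schwarz gives $|\int\Phi\,d(\nu-N\mu)|\ll(NT)^{1/2}\|\nabla\Phi\|_2$. Replacing each $m_{x,T}$ by the Dirac mass at $x$ gives (2.4). ∎

Most periodic points are known to have exponentially large degree; see [DY]. We need a count with an explicit exponent.

**Lemma 2.2.** *For every $\varepsilon>0$, the number of periodic points of degree at most $B$ over $K$ is $O_\varepsilon(B^{2+\varepsilon})$.*

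*Proof.* This number $N$ is finite by Northcott's theorem. We may assume that $B$ is a large integer. Put $k=2B$, and work at an archimedean place.

By [Ma], there is $s>0$ such that $\log\mu(B(z,\rho))/\log\rho\to s$ as $\rho\to0$, for $\mu$-almost every $z$. Fix $0<\beta<s$ and put $\gamma=(s+\beta)/(s-\beta)$. There is a set of measure at least $1/2$ on which
$$\rho^{s+\beta}\le\mu(B(z,\rho))\le\rho^{s-\beta}$$
for all $\rho$ below a fixed threshold.

Define $\rho$ by $(4\rho)^{-(s-\beta)}=2k$. A maximal $4\rho$-separated subset of this set has at least $k$ points $z_1,\dots,z_k$. Choose $\rho^{-1}$-Lipschitz functions $\phi_i\ge0$ equal to $1$ on $B(z_i,\rho)$ and to $0$ outside the disjoint open balls $B(z_i,2\rho)$. Then $\|\nabla\phi_i\|_2\ll1$ and $\int\phi_i\,d\mu\gg k^{-\gamma}$.

For a Galois orbit $O$ of at most $B$ periodic points, put $a_O(\Phi)=\sum_{x\in O}\Phi(x)-|O|\int\Phi\,d\mu$. The orbit misses at least $k/2$ of the balls, and for these indices $|a_O(\phi_i)|\gg|O|k^{-\gamma}$. Take $\Phi=\sum\pm\phi_i$ with independent random signs. By Khintchine's inequality, the mean of $|a_O(\Phi)|$ is $\gg|O|k^{1/2-\gamma}$. Hence some choice of signs gives
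$$\sum_O|a_O(\Phi)|\gg Nk^{1/2-\gamma}.$$

Apply (2.4) separately to the union of the orbits with $a_O(\Phi)\ge0$ and to the union of the others, with $T$ a large multiple of $\log (Nk)$. The same sum is then $\ll(Nk\log(Nk))^{1/2}$. Thus $N\ll k^{2\gamma}\log(Nk)$, and $\gamma$ can be taken arbitrarily close to $1$. ∎

## 3. Fields of definition of cycles

Let $r(C)$ be the number of Galois conjugates of a cycle $C$, regarded as a set.

**Proposition 3.1.** *If $f$ is not PCF, then for each $r$ only finitely many cycles satisfy $r(C)\le r$.*

The case $r=1$ follows from [FP]. We adapt their strategy to all $r$, and use a critical point with infinite orbit in place of the classification of periodic curves.

Enlarging $K$, we may assume that the critical points are $K$-rational. Let $\Omega\neq\emptyset$ be the set of critical points with infinite orbit. Choose an integer $B\ge0$ with $\hat h(c)\le d^B\hat h(c')$ for all $c,c'\in\Omega$. Fix a good place $v$, of residue characteristic $p\nmid d$, such that reduction is injective on
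$$\Omega_B=\{f^j(c):c\in\Omega,\ 0\le j\le B\}.$$
A tilde denotes reduction at $v$. We normalize the bihomogeneous equation $H$ of a curve in $(\mathbb P^1)^2$ so that its largest coefficient has absolute value $1$. The reduction of the curve is $\{\tilde H=0\}$.

**Lemma 3.2.** *Let $Z\subset(\mathbb P^1)^2$ be an irreducible curve over $\overline K$ that is periodic under $f\times f$ and is not a fibre of either projection. Let $Q\ge1$ be a power of $p$. If the reduction of $Z$ contains the graph $y=x^Q$, then $Q=1$ and $Z$ is the diagonal.*

*Proof.* Let $k$ be the period of $Z$. The normalization of $Z$ has an endomorphism $u$ and nonconstant projections $\pi_1,\pi_2$ with
$$\pi_i\circ u=f^k\circ\pi_i.\tag{3.1}$$
Since $\deg u=d^k>1$, its genus is at most $1$. Genus $1$ would make $f^k$ a Lattès map, hence PCF. So the normalization is $\mathbb P^1$.

Let $\zeta$ be the Gauss point, so that $f^{-1}(\zeta)=\{\zeta\}$. The finite set $A=\pi_1^{-1}(\zeta)\cup\pi_2^{-1}(\zeta)$ of type II points satisfies $u^{-1}(A)=A$. Each of its points is therefore totally invariant under an iterate of $u$. The iterated preimages of a type II point equidistribute to the canonical measure of $u$ [FRL2, Théorème A]. Hence $A$ is a single point.

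After a change of coordinate over $\overline K$, we have $A=\{\zeta\}$. This means that $\pi_1$ and $\pi_2$ have good reduction. All but finitely many points of the reduction of $Z$ lift to $Z$, so the hypothesis gives $\tilde\pi_2=\tilde\pi_1^{\,Q}$. Thus $\deg\pi_2=Q\deg\pi_1$. By (3.1), $\hat h\circ\pi_i$ is $\deg\pi_i$ times the canonical height of $u$. Therefore
$$\hat h\circ\pi_2=Q\,\hat h\circ\pi_1.\tag{3.2}$$

Let $c\in\Omega$. Its backward orbit is infinite, so we can choose $t$ such that $\pi_2$ is unramified at $t$ and $x=\pi_1(t)$ satisfies $f^a(x)=c$ for some $a\geq 0$. Put $y=\pi_2(t)$.

The $u$-orbit of $t$ is infinite. For large $j$, the map $\pi_1$ is therefore unramified at $u^j(t)$, while $f^{kj}$ is ramified at $x$. By (3.1) for $i=1$, the map $u^j$ is ramified at $t$. By (3.1) for $i=2$, the map $f^{kj}$ is ramified at $y$. So $c'=f^b(y)$ is critical for some $b\ge0$, and (3.2) gives
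$$\hat h(c')=Q\,d^{\,b-a}\,\hat h(c).\tag{3.3}$$
In particular $c'\in\Omega$.

Thus multiplication by $Q$ preserves the finite nonempty image of $\hat h(\Omega)$ in $\mathbb R_{>0}/d^{\mathbb Z}$. Some positive power of $Q$ is then a power of $d$. Since $p\nmid d$, we get $Q=1$.

Now $\tilde x=\tilde y$, and $|a-b|\le B$ by (3.3). For $m=\max\{a,b\}$, the points $f^m(x)$ and $f^m(y)$ lie in $\Omega_B$ and have the same reduction, so they are equal. Hence $\pi_1$ and $\pi_2$ agree at the infinitely many points $u^j(t)$ with $kj\ge m$. Thus $\pi_1=\pi_2$. ∎

*Proof of Proposition 3.1.* Suppose that infinitely many cycles satisfy $r(C)\le r$.

**Step 1: a congruence.** Let $E$ be the compositum of all extensions of $K_v$ of degree at most $r$. It is a finite extension of $K_v$; let $q$ be the size of its residue field. The group $\operatorname{Gal}(\overline E/E)$ preserves each of our cycles $C$. It commutes with $f$, so it acts on $C$ through powers of $f$. Hence $C\subset\mathbb P^1(E^{\rm ab})$.

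By Lubin–Tate theory [LT], $E^{\rm ab}$ is the increasing union of the fields $E_m=E^{\rm ur}(\omega_m)$, $m\ge1$. Here $\omega_m$ is a primitive torsion point of level $m$ of a Lubin–Tate group. It is a uniformizer of $E_m$ and generates the valuation ring of $E_m$ over that of $E^{\rm ur}$. Put $\theta=|\omega_1|_v<1$.

If $C\subset\mathbb P^1(E_1)$, let $\tau\in\operatorname{Gal}(E_1/E)$ lift Frobenius. Then $\|\tau x,x^q\|_v\le\theta$ for all $x\in C$.

Otherwise, take $m\ge2$ minimal with $C\subset\mathbb P^1(E_m)$. Some $\tau\in\operatorname{Gal}(E_m/E_{m-1})$ acts nontrivially on $C$, hence without fixed points. In the formal group, $\tau\omega_m$ differs from $\omega_m$ by a torsion point of level $1$. So $|\tau\omega_m-\omega_m|_v\le\theta$, and $0<\|\tau x,x\|_v\le\theta$ for all $x\in C$.

Pass to an infinite family of cycles for which the same case occurs, and put $Q=q$ or $Q=1$ accordingly. Let $W_C=\{(x,\tau x):x\in C\}$, which is the graph of a power of $f$ on $C$. Put $W=\bigcup_C W_C$. Then $(f\times f)(W)=W$, and
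$$\|y,x^Q\|_v\le\theta\quad\text{for all }(x,y)\in W.\tag{3.4}$$
If $Q=1$, then $W$ misses the diagonal.

**Step 2: $W$ is not Zariski dense.** Otherwise $W$ contains a generic sequence, that is, one with finitely many terms in each proper subvariety. These points are periodic for $f\times f$. Since $v$ is good, Yuan's theorem [Yu] says that their Galois orbits equidistribute to the Dirac mass at the Gauss point of the Berkovich space of $(\mathbb P^1)^2$.

The function $\|y,x^Q\|_v$ extends continuously to this space. It is at most $1$, and equals $1$ at the Gauss point. So its averages over these Galois orbits tend to $1$. However, the stabilizer of $C$ has index at most $r$ and preserves $W_C$. By (3.4), each average is at most $1-(1-\theta)/r$, a contradiction.

**Step 3: conclusion.** The Zariski closure of $W$ thus consists of finitely many points and a nonempty finite set of irreducible curves, which $f\times f$ permutes. None of these curves is a fibre, since a fibre contains at most one point of $W$. If $Q=1$, none is the diagonal.

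Let $H$ be the product of their normalized equations. By Lemma 3.2, the binary form $G(x)=H(x,x^Q)$ has nonzero reduction. Let $a_1,\dots,a_e$ be its roots, with multiplicity. For all but finitely many $C$ in our family, $H$ vanishes on $W_C$. Using homogeneous coordinates of norm $1$, we then get from (3.4) that
$$\prod_{i=1}^e\|x,a_i\|_v=|G(x)|_v\le\theta\qquad(x\in C).$$

If $C$ has period $n$, at least $n/e$ of its points therefore lie in one ball of radius $\theta^{1/e}<1$. Let $X$ be the union of the conjugates of $C$. Since $g_v=\ell_v\ge0$, we obtain $E_v(X)\gg n^2$ for large $n$. But $|X|\le rn$, so Lemma 2.1 gives $E_v(X)\le O(n\log n)$. This is a contradiction. ∎

## 4. Non-PCF maps over number fields

### Proof of Theorem C

Enlarge $K$ and $S$ so that $c\in\mathbb P^1(K)$ and all places outside $S$ are good. Fix $v\in S$, and let $L_0\ge2$ be a Lipschitz constant of $f$ for the chordal metric at $v$.

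We first show that, with at most one exception, every cycle $C$ satisfies
$$\ell(x,c)\ll n\qquad(x\in C),\tag{4.1}$$
where $n$ is its period. Since $c$ is critical, there is $A_1$ such that $f$ is $A_1\rho$-Lipschitz on the closed ball of radius $2\rho$ about $c$, for all small $\rho$. Suppose that $\rho=\|x,c\|$ is this small and that $A_1\rho L_0^{n-1}\le1/2$. On the closed ball of radius $\rho$ about $x$, the map $f^n$ then contracts the distance to $x$ by a factor of at least $2$. Hence $c$ is attracted to $C$. This can happen for at most one cycle, which proves (4.1).

Now let $C$ have large period $n$. Let $X$ be the union of its conjugates, and put $N=|X|=n\,r(C)$. Then (4.1) holds on all of $X$. We claim that
$$\sum_{x\in X}g_v(x,c)\le O\big(n+N^{3/4}\log N\big).\tag{4.2}$$

Put $T=N^{1/4}$, $\nu=\sum_{x\in X} m_{x,T}$ and $t_x=\ell(x,c)$. Let $Y=\{x\in X:t_x>T-1\}$. For $x\notin Y$, use the equality case of (2.2). For $x\in Y$, use that $g$ is bounded below. This gives
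$$\sum_{x\in X}g(x,c)\le\langle\nu,m_{c,T}\rangle+O\Big(1+\sum_{x\in Y}t_x\Big).$$
By Cauchy–Schwarz, (2.2) and (2.3),
$$|\langle\nu,m_{c,T}\rangle|\ll (NT)^{1/2}T^{1/2}=N^{3/4}.$$

If $Y\neq\emptyset$, choose $x_0\in Y$ with $t_{x_0}$ maximal. It contributes $O(n)$ by (4.1). For $x\in Y\setminus\{x_0\}$, we have $\ell(x,x_0)\ge t_x-\log2$.

Put $T_0=A_0\log2N$. Using (4.1), fix a constant $\kappa>0$ with $\kappa\log L_0\le1/4$ and $\kappa t_x\le n$ for all $x\in X$. For $x\in Y\setminus\{x_0\}$ and $0\le j<\kappa t_x$, we have
$$\ell(f^jx_0,f^jx)\ge \tfrac34t_x-\log2\ge T_0+\tfrac12t_x,$$
because $N$ is large.

The pairs $(f^jx_0,f^jx)$ consist of distinct points of $X$. They are also pairwise different: the first coordinate determines $j<n$, and the second then determines $x$. So (2.3), applied with $T_0$, gives
$$\sum_{x\in Y\setminus\{x_0\}}t_x^2\ll N\log N.$$
Since $t_x>T-1$ on $Y$, it follows that $\sum_{x\in Y\setminus\{x_0\}}t_x\ll N^{3/4}\log N$. This proves (4.2).

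Suppose that $C$ violates the conclusion of Theorem C. Then $g_v(x,c)=0$ for all $x\in X$ and $v\notin S$. By (2.1) and (4.2),
$$0<\hat h(c)\ll \frac1{r(C)}+N^{-1/4}\log N.$$
By Proposition 3.1, the right side tends to $0$ as $n\to\infty$. Hence $n$ is bounded. ∎

### Consequences for multipliers

**Lemma 4.1.** *Suppose that $f$ is not PCF. There is a finite set $S_f$ of places of $K$, containing the archimedean ones, with the following properties.*

(a) *At each place $w$ of $\overline K$ not above $S_f$, all cycles satisfy $|\lambda(C)|_w\le1$, and at most $2d-2$ cycles satisfy $|\lambda(C)|_w<1$.*

(b) *For each finite $S\supset S_f$, all but finitely many cycles satisfy $|\lambda(C)|_w<1$ for some $w$ not above $S$.*

*Proof.* Let $F$ be a homogeneous lift of $f$. The chordal norm of the derivative of $f$ at $x$ is
$$\frac{|\det DF(x)|\,\|x\|^2}{|d|\,\|F(x)\|^2}.$$
Outside a finite set $S_f$ containing all places that are not good, this equals $\prod_c\|x,c\|_w$. The product is over the $2d-2$ critical points, with multiplicity. Thus $|\lambda(C)|_w\le1$, with strict inequality exactly when some $x\in C$ is congruent to a critical point $c$. Theorem C now gives (b).

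Suppose that $|\lambda(C)|_w<1$, and let $n$ be the period of $C$. In a coordinate centred at $x$ on its residue disc, $f^n$ is a power series with integral coefficients. So $|f^n(z)|_w\le|z|_w\max\{|\lambda(C)|_w,|z|_w\}$. The whole disc, including $c$, is therefore attracted to $C$. A critical point is attracted to at most one cycle, which proves (a). ∎

**Proposition 4.2.** *Let $f$ and $f_1$ be non-PCF maps of degree $d$ over $K$, possibly equal. Let $S\supset S_f\cup S_{f_1}$ be finite. All but finitely many cycles $C$ of $f$ have the following properties.*

(i) *At most $2d-2$ cycles of $f$ have multiplier $\lambda(C)$.*

(ii) *For every cycle $C_1$ of $f_1$, the number $\alpha=\lambda(C)\lambda(C_1)$ is not an $S$-unit, and*
$$\min\{r(C),r(C_1)\}\le(4d-4)\,\delta_K(\alpha).$$

*Proof.* By Lemma 4.1(b), we may assume that $|\lambda(C)|_w<1$ for some $w$ not above $S$. Lemma 4.1(a) then gives (i), and also $|\alpha|_w<1$.

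Let $\alpha^e$ have degree $D$ over $K$. The automorphisms $\sigma$ that fix $\alpha^e$ have Haar measure $1/D$ in $\operatorname{Gal}(\overline K/K)$. Each of them satisfies $|\lambda(\sigma C)\lambda(\sigma C_1)|_w<1$. So $|\lambda(\sigma C)|_w<1$ or $|\lambda(\sigma C_1)|_w<1$. By Lemma 4.1(a),
$$\frac1D\le\frac{2d-2}{r(C)}+\frac{2d-2}{r(C_1)}.\qquad∎$$

## 5. Postcritically finite maps

Here we prove Theorem A for a non-exceptional PCF map over a number field $K\subset\mathbb C$. We show that unusually large multipliers are exponentially rare, while almost every periodic point has a conjugate with such a multiplier.

Let $P=\bigcup_{j\ge1}f^j(\operatorname{Crit}f)$, a finite set. Let $\mu$ be the canonical measure on the Riemann sphere. Its potentials are Hölder continuous, so $\mu(B(z,\rho))\ll\rho^\alpha$ for some $\alpha>0$. With $\|f'\|$ the spherical norm of the derivative, put
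$$\varphi=\log\|f'\|,\qquad L=\int\varphi\,d\mu,\qquad\Delta_j=\sum_{i<j}\varphi\circ f^i-jL.$$
The function $\varphi(z)-\sum_c\log\|z,c\|$ is smooth, where $c$ runs over the critical points with multiplicity.

Let $\Lambda\Phi(z)=d^{-1}\sum_{f(y)=z}\Phi(y)$, with preimages counted with multiplicity. Then $\int\Lambda\Phi\,d\mu=\int\Phi\,d\mu$.

**Lemma 5.1.** *For every $\varepsilon>0$, there are $\eta>0$ and a $\mu$-integrable function $V$, locally bounded outside $P$, such that*
$$\Lambda^j\mathbf 1_{\{|\Delta_j|\ge\varepsilon n\}}(z)\le V(z)\,d^{-\eta n}\qquad(z\notin P,\ 1\le j\le n).$$

*Proof.* Fix two disjoint cycles of period at least $3$. Choose $\rho_0$ so small that every disc of radius $\rho_0$ misses one of them. For $z\notin P$, put $\rho=\min\{\rho_0,\operatorname{dist}(z,P)\}$.

Every inverse branch $\gamma$ of $f^j$ is defined and univalent on $B(z,\rho)$, and omits one of the two cycles. By Montel's theorem, $\gamma$ maps a concentric disc of radius comparable to $\rho$ into the hemisphere centred at $\gamma(z)$. Koebe's theorem then gives $|\nabla\log\|\gamma'\||(z)\ll1/\rho$, uniformly in $j$, $z$ and $\gamma$.

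Integrate this bound along a path from $z$ to $w$ that avoids $P$ and is radial near $P$. Lifting the path gives a bijection $y\mapsto y'$ from $f^{-j}(z)$ to $f^{-j}(w)$ such that
$$|\Delta_j(y)-\Delta_j(y')|\le R(z)+R(w),\qquad R=A_2\big(1-\log\operatorname{dist}(\cdot,P)\big),\tag{5.1}$$
for a constant $A_2$. The function $e^{tR}$ is $\mu$-integrable for small $t>0$. Put $\bar R=\int R\,d\mu$.

Fix an integer $s\ge12\bar R/\varepsilon$. The mean of $R+\Lambda^sR$ is $2\bar R$, so we can fix $w\notin P$ with
$$R(w)+\Lambda^sR(w)\le2\bar R.$$
The function $\Lambda^s\Delta_s$ has mean zero. Hence (5.1) gives $|\Lambda^s\Delta_s(w)|\le R(w)+\bar R\le3\bar R$.

Let $Z_j(t,z)=\Lambda^j(e^{t\Delta_j})(z)$. By (5.1), $Z_j(t,z)\le e^{|t|(R(z)+R(w))}Z_j(t,w)$. Therefore
$$Z_{j+s}(t,w)=d^{-s}\sum_{f^s(y)=w}e^{t\Delta_s(y)}Z_j(t,y)\le \Theta(t)\,Z_j(t,w),$$
where
$$\Theta(t)=d^{-s}\sum_{f^s(y)=w}e^{t\Delta_s(y)+|t|(R(y)+R(w))}\le1+5\bar R|t|+O(t^2).$$
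This is a fixed finite sum over points outside $P$.

Fix $t>0$ so small that $e^{tR}$ is integrable and $\Theta(\pm t)\le e^{6\bar Rt}\le e^{t\varepsilon s/2}$. Iterating gives $Z_j(\pm t,z)\ll e^{tR(z)}e^{t\varepsilon j/2}$. By Markov's inequality, the left side in the lemma is $\ll e^{tR(z)}e^{-t\varepsilon n/2}$. ∎

Zdunik's theorem [Zd, Proposition 4], in the form given in [Hu, §2], says that a non-exceptional map has infinitely many periodic points with characteristic exponent greater than $L$. So we can fix a repelling periodic point $a\notin P$, of period $k$, and $\varepsilon>0$ such that
$$\Delta_k(a)>100\,\varepsilon k.$$
Take $\eta\le1/10$ as in Lemma 5.1 for this $\varepsilon$. We may assume that $n$ is large.

Let $F_n$ be the set of fixed points of $f^n$. It has at most $d^n+1$ elements, and $f$ permutes it. Let $X\subset F_n$ be Galois-stable, and let $\operatorname{Lip}\Phi\le e^{O(n)}$. By (2.4), with $T$ a large multiple of $n$,
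$$\Big|\sum_{x\in X}\Phi(x)-|X|\int\Phi\,d\mu\Big|\ll(nd^n)^{1/2}\|\nabla\Phi\|_2+1.\tag{5.2}$$
All test functions below satisfy this Lipschitz bound.

**Step 1: cutoff functions.** Fix $A\ge\max\varphi$ so large that $\mu\{\varphi<-An\}\ll d^{-2n}$. Put $\varphi_n=\max\{\varphi,-An\}$. The singularities of $\varphi$ are logarithmic, so $\|\nabla\varphi_n\|_2^2\ll n$ and $\operatorname{Lip}\varphi_n\le e^{O(n)}$. For $1\le j\le n$, define
$$\chi_j=\min\Big\{1,\Big(\Big|\sum_{i<j}\varphi_n\circ f^i-jL\Big|-\varepsilon n\Big)_+\Big\}.$$
Outside a set of $\mu$-measure $O(d^{-n})$, we have $\chi_j\le\mathbf 1_{\{|\Delta_j|\ge\varepsilon n\}}$. Composition with $f$ multiplies Dirichlet energy by $d$. Together with Lemma 5.1, these facts give
$$\int\chi_j\,d\mu\ll d^{-\eta n},\qquad\|\nabla\chi_j\|_2\ll(nd^j)^{1/2}.\tag{5.3}$$

Since $f$ is PCF, every $x\in F_n\setminus P$ is repelling. Thus $\sum_{i<n}\varphi(f^ix)>0$. As $\varphi\le A$, it follows that $\varphi=\varphi_n$ along the orbit of $x$. Consequently
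$$x\in F_n\setminus P\ \text{ and }\ |\Delta_j(x)|\ge\varepsilon n+1\quad\Longrightarrow\quad\chi_j(x)=1.\tag{5.4}$$

**Step 2: large multipliers are rare.** Let
$$H=\{x\in F_n:\Delta_n(x)\ge3\varepsilon n\}.$$
Put $i=\lfloor n/2\rfloor$. For $x\in H\setminus P$, (5.4) gives $\chi_i(x)+\chi_{n-i}(f^ix)\ge1$. Summing over $F_n$ and using (5.2) and (5.3), we get
$$|H|\ll d^{(1-\eta)n}+nd^{3n/4}\ll d^{(1-\eta)n}.\tag{5.5}$$

**Step 3: most periodic points very near $a$ lie in $H$.** Let $\gamma$ be the inverse branch of $f^k$ that fixes $a$. Choose a small disc $U$ about $a$ such that $\overline U\cap P=\emptyset$, $\gamma(U)\subset U$, and $\Delta_k\ge100\varepsilon k$ on $U$. Fix a smooth function $0\le\psi_0\le1$ with compact support in $U$ and $\psi_0(a)=1$. Since $a$ lies in the Julia set, $\int\psi_0\,d\mu>0$.

Put $m=k\lfloor n/(10k)\rfloor$. Let $\psi=\psi_0\circ f^m$ on $\gamma^{m/k}(U)$, and $\psi=0$ elsewhere. Then
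$$\Lambda^m\psi=d^{-m}\psi_0,\qquad\|\nabla\psi\|_2=\|\nabla\psi_0\|_2,\qquad\Delta_m\ge9\varepsilon n\ \text{ on }\{\psi>0\}.\tag{5.6}$$
Write $n=m+j_1+j_2$ with $|j_1-j_2|\le1$, and set
$$\Phi_1=\psi\cdot(\chi_{j_1}\circ f^m),\qquad\Phi_2=\chi_{j_2}\cdot(\psi\circ f^{j_2}).$$

Suppose that $x\in F_n\setminus H$ and $\psi(x)>0$. Then the cycle of $x$ misses $P$. By (5.6), one of $\Delta_{j_1}(f^mx)$ and $\Delta_{j_2}(f^{m+j_1}x)$ is at most $-3\varepsilon n$. By (5.4) and $f^n(x)=x$,
$$\psi(x)\le\Phi_1(x)+\Phi_2(f^{m+j_1}x).\tag{5.7}$$

By (5.3) and (5.6),
$$\int\Phi_1\,d\mu=d^{-m}\int\psi_0\chi_{j_1}\,d\mu\ll d^{-m-\eta n}.$$
Since $V$ is bounded on $U$, Lemma 5.1 gives
$$\int\Phi_2\,d\mu\le\int\psi\,\Lambda^{j_2}\mathbf 1_{\{|\Delta_{j_2}|\ge\varepsilon n\}}\,d\mu+O(d^{-n})\ll d^{-m-\eta n}.$$
Also $\|\nabla\Phi_i\|_2^2\ll nd^{m+j_i}\ll nd^{0.55n}$ for $i=1,2$. Summing (5.7) and applying (5.2) to $F_n$, we obtain
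$$\sum_{x\in F_n\setminus H}\psi(x)\ll d^{n-m-\eta n}+nd^{0.775n}\ll d^{n-m-\eta n}.\tag{5.8}$$
The last step uses $n-m-\eta n\ge0.8n$.

**Step 4: Galois conjugates.** Let $X$ be the set of points of $F_n$ with no conjugate in $H$. It is Galois-stable and disjoint from $H$. By (5.2), (5.6) and (5.8),
$$|X|\,d^{-m}\int\psi_0\,d\mu\le\sum_{x\in X}\psi(x)+O\big((nd^n)^{1/2}\big)\ll d^{n-m-\eta n}.$$
Hence $|X|\ll d^{(1-\eta)n}$.

Let $O$ be a Galois orbit of points of period $n$ that is not contained in $X$ and on which $\delta_K(\lambda)\le D$. Pick $y\in O\cap H$ and $e\ge1$ with $[K(\lambda(y)^e):K]\le D$. The automorphisms that fix $\lambda(y)^e$ form a subgroup of index at most $D$. Each such $\sigma$ satisfies $|\lambda(\sigma y)|=|\lambda(y)|$, so $\sigma y\in H$. Thus $|O|\le D\,|O\cap H|$.

The number of points counted in Theorem A is therefore at most $|X|+D|H|$. By (5.5), this is $\ll D\,d^{(1-\eta)n}$. ∎

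## 6. Maps with complex coefficients

### Proof of Theorem B

Let $\bar f$ be the complex conjugate of $f$. It is not PCF, and its cycles $\bar C$ satisfy $\lambda(C)\lambda(\bar C)=|\lambda(C)|^2$. For the group $\Gamma$ in (4), choose a finitely generated subgroup $\Gamma_0$ that contains a positive power of each element of $\Gamma$.

Enlarging $K$ can only decrease $\delta_K$. We may therefore assume that $K$ is the fraction field of a finitely generated, integrally closed $\mathbb Q$-algebra $\mathcal R$ with two properties: $f$ and $\bar f$ have homogeneous lifts over $\mathcal R$ with unit resultants, and $\Gamma_0\subset\mathcal R^*$.

**Choice of a specialization.** We need a homomorphism $s:\mathcal R\to\overline{\mathbb Q}$ such that neither $f_s$ nor $(\bar f)_s$ is PCF. By Noether normalization, there is $b$ such that the closed points of degree at most $b$ are Zariski dense in $\operatorname{Spec}\mathcal R$.

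By [BIJL, Theorem 1.1], the moduli space $\mathcal M_d$ has only finitely many PCF points of degree at most $b$ outside the flexible Lattès locus. Together with that locus, they form a Zariski closed set defined over $\mathbb Q$, all of whose complex points are PCF. The maps $f$ and $\bar f$ define two morphisms $\operatorname{Spec}\mathcal R\to\mathcal M_d$. The preimages of this closed set miss the generic point, so they are proper closed subsets. Any closed point of degree at most $b$ outside them gives the required $s$.

Let $K_s=s(\mathcal R)$, a number field. Extend $s$ to a place $\overline K\to\overline{\mathbb Q}\cup\{\infty\}$.

**Specialization of cycles.** The fixed-point divisor of $f^n$ specializes to that of $f_s^n$. So if $k\ge2$ distinct periodic points specialize to $z$, then $z$ is a fixed point of multiplicity at least $k$ of some iterate of $f_s$. In particular, $z$ is parabolic.

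The map $f_s$ has finitely many parabolic points. In characteristic zero, their multiplicities as fixed points of $f_s^n$ are bounded independently of $n$. After discarding finitely many cycles, specialization is therefore injective on periodic points. It then preserves periods, and $\lambda(C_s)=s(\lambda(C))$. The same holds for $\bar f$.

By good reduction, the multipliers of $f$ and $\bar f$ lie in every valuation ring of $\overline K$ that contains $\mathcal R$. They are thus integral over $\mathcal R$. If $\alpha$ is integral over $\mathcal R$, the minimal polynomial over $K$ of each power of $\alpha$ has coefficients in $\mathcal R$. Hence
$$\delta_{K_s}(s(\alpha))\le\delta_K(\alpha).\tag{6.1}$$

**Conclusion.** For the statements about $\lambda(C)$, take $(f_1,C_1)=(f,C)$. For those about $|\lambda(C)|$, take $(f_1,C_1)=(\bar f,\bar C)$. Then $\alpha=\lambda(C)\lambda(C_1)$ is $\lambda(C)^2$ or $|\lambda(C)|^2$, respectively. Apply Proposition 4.2 to the specialized maps, with $S$ so large that $s(\Gamma_0)$ consists of $S$-units. In total we exclude a finite set of cycles that does not depend on $n$ or $D$.

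Let $C$ be one of the remaining cycles, satisfying the condition in (1). Then $\delta_K(\alpha)\le D$. By (6.1) and Proposition 4.2(ii), one of $C_s$ and $(C_1)_s$ has at most $(4d-4)D$ conjugates over $K_s$. Proposition 3.1 gives (1).

If the period is at most $n$, the points of that specialized cycle have degree at most $(4d-4)nD$ over $K_s$. Lemma 2.2 gives (2).

Equal multipliers have equal specializations, so Proposition 4.2(i) gives (3).

Finally, if $\alpha\in\Gamma$, then a positive power of $s(\alpha)$ lies in $s(\Gamma_0)$. So $s(\alpha)$ is an $S$-unit, and Proposition 4.2(ii) gives (4). ∎

### Proof of Theorem A

If $f$ is not PCF, Theorem B(2) bounds the count by a constant times
$$\min\{d^n,(nD)^3\}\le d^{2n/3}\,nD\ll D\,d^{3n/4}.$$

If $f$ is PCF and non-exceptional, Thurston's rigidity theorem [DH] implies that it is Möbius conjugate to a map over $\overline{\mathbb Q}$. Replace $f$ by this map, and enlarge $K$ to contain its coefficients. Then $K_0=K\cap\overline{\mathbb Q}$ is a number field, and $[K(\alpha):K]=[K_0(\alpha):K_0]$ for every algebraic number $\alpha$. The result follows from §5, applied over $K_0$. ∎

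### Sharpness of Theorem B(3)

For $0<a<1$, let
$$f(z)=z\,\frac{z^{d-1}+a}{az^{d-1}+1}.$$
The fixed point $0$ is attracting but not superattracting, so $f$ is not PCF. The map commutes with the group $G$ of order $2d-2$ generated by $z\mapsto1/z$ and the rotations by $(d-1)$th roots of unity.

Let $n>2d-2$ be prime. An element of $G$ that preserves a cycle of period $n$ acts on it as a power of $f$, with order dividing both $n$ and $2d-2$. It therefore fixes at least three points, and is the identity. So $G$ acts freely on the cycles of period $n$, and each multiplier of such a cycle is shared by at least $2d-2$ cycles. By Theorem B(1), any one value is the multiplier of only finitely many cycles. Hence the bound $2d-2$ is attained by infinitely many values.
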